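# A Chvátal–Erdős theorem for digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every strongly $10^6a^5$-connected digraph with independence number at most $a$ has a directed Hamilton cycle. Whether any function of $a$ suffices was an open question, discussed by Jackson and Ordaz in 1990 and restated by Kühn and Osthus. We also prove that connectivity polynomial in $a$ forces cycles of every length from $2a+1$ to the number of vertices, a range that is best possible, and that connectivity polynomial in $a$ and $k$ forces $k$-linkedness.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs, but 2-cycles are allowed. Paths and cycles in digraphs are directed unless stated otherwise. The *independence number* $\alpha(D)$ is the largest size of a vertex set spanning no arc. The *connectivity* $\kappa(D)$ is the least number of vertices whose deletion leaves a single vertex or a digraph that is not strongly connected.

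Chvátal and Erdős [5] proved that a graph on at least three vertices with $\kappa\ge\alpha$ is Hamiltonian. The cycle lengths of such graphs are now well understood. Jackson and Ordaz [11] conjectured that $\kappa>\alpha$ implies pancyclicity. Keevash and Sudakov [12] proved this up to a constant factor, Draganić, Munhá Correia and Sudakov [7] proved it asymptotically, and Letzter [15] proved it for large graphs. Liu, Yang and Zeng [17] recently extended it to large graphs with $\kappa\ge\alpha$ that contain a triangle.

For digraphs, even a qualitative form of the original theorem has been missing.

**Question** (see Jackson and Ordaz [11], and Kühn and Osthus [14, §2.4]). *Is there a function $f_0$ such that every digraph $D$ with $\alpha(D)\le a$ and $\kappa(D)\ge f_0(a)$ has a Hamilton cycle?*

The question is still listed as open in 2026 [18]. The case $a=1$ is Camion's theorem [3], and to our knowledge no other case was known. A strongly connected digraph with $\alpha\le2$ has a Hamilton path (Chen and Manalastas [4]). Every nontrivial strongly connected digraph is covered by $\alpha$ cycles, not necessarily disjoint (Bessy and Thomassé [2]).

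Hamilton cycles have been obtained when $\alpha$ is replaced by the larger parameter $\alpha_2$, the maximum size of a set spanning no 2-cycle. For $\alpha_2\le a$, Jackson [10] showed that connectivity $2^a(a+2)!$ suffices. Ai and Shi [1] reduced this to $O(a^2)$, and Li and Ning [16] to $O(a\log^4a/(\log\log a)^2)$. These results say nothing about oriented graphs, where $\alpha_2$ is the number of vertices.

We answer the question affirmatively, with a polynomial bound.

**Theorem 1.** *If $\alpha(D)\le a$ and $\kappa(D)\ge10^6a^5$, then $D$ has a Hamilton cycle. Moreover, for any distinct vertices $u,v$ it has a Hamilton path from $u$ to $v$.*

We also prove a directed counterpart of the pancyclicity results above.

**Theorem 2.** *If $D$ has $n$ vertices, $\alpha(D)\le a$ and $\kappa(D)\ge10^8a^9$, then $D$ has a cycle of every length $\ell$ with $2a+1\le\ell\le n$.*

This range cannot be extended under any connectivity assumption. Replace each vertex of a directed $(2a+1)$-cycle by a transitive tournament on $K$ vertices, with all arcs from each tournament to the next. The result has $\alpha=a$, $\kappa\ge K$, and no cycle shorter than $2a+1$.

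A digraph is *$k$-linked* if for any distinct vertices $u_1,\dots,u_k,v_1,\dots,v_k$ it has vertex-disjoint paths from $u_i$ to $v_i$, for $1\le i\le k$. Thomassen proved that highly connected semicomplete digraphs (the case $\alpha=1$) are $k$-linked [21], but that no amount of connectivity makes a general digraph 2-linked [22]. We show that bounded independence number is enough.

**Theorem 3.** *If $\alpha(D)\le a$ and $\kappa(D)\ge500(a^3+a^2k^3)$, then $D$ is $k$-linked.*

**The method.** Two difficulties must be overcome.

First, Menger's theorem gives no control over which vertex is joined to which, so closing up a family of paths may produce several cycles. We build a small network of $2\times2$ switches that is connected only in the *undirected* sense, and we join its loose ends arbitrarily. After contracting the switches, the result is Eulerian, and an Euler tour gives a single cycle (Section 3).

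Second, the paths from Menger's theorem can be arbitrarily long, and they may swallow the whole neighbourhood of a vertex that we still have to cover. We show that a minimal system of paths has a very small dominating set. We then find a bounded set that dominates the digraph in two steps, even after any such system is deleted (Section 4).

Combining dominating sets, linking paths and the Gallai–Milgram theorem is a strategy from the work on tournaments of Kühn, Lapinskas, Osthus and Patel [13] and of Pokrovskiy [20]. Networks of switches also appear in [13]. Our use of domination number as a measure of size was suggested by the work of Harutyunyan, Le, Newman and Thomassé [9].

## 2. Preliminaries

Throughout, $a$ is a positive integer, $D$ has vertex set $V$ and $n$ vertices, $\alpha(D)\le a$, and $\kappa=\kappa(D)$. "Disjoint" means vertex-disjoint, and a path may be a single vertex. Each statement has a *dual*, obtained by reversing all arcs. We use three standard facts.

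**(M)** (Menger.) All in-degrees and out-degrees are at least $\kappa$. If $\kappa\ge|F|+m$, then any two $m$-subsets of $V\setminus F$, not necessarily disjoint, are joined by $m$ disjoint paths in $D-F$.

**(GM)** (Gallai and Milgram [8].) Every $S\subseteq V$ can be partitioned into at most $a$ paths. Hence $S$ contains a path with at least $|S|/a$ vertices, and $S$ can be partitioned into exactly $j$ paths whenever $a\le j\le|S|$.

**(T)** (Weighted Turán theorem [19].) For positive weights $w$ on a nonempty set $S\subseteq V$,
$$\sum_{u\in S}w(u)^2+2\sum_{\{u,v\}\subseteq S\text{ adjacent}}w(u)w(v)\ \ge\ \frac{w(S)^2}{a}.$$
Averaging with respect to $w$ shows that some $u\in S$, together with its in-neighbours in $S$, has weight at least $w(S)/(2a)$. With unit weights, the inequality shows that $D[S]$ has average in-degree at least $(|S|/a-1)/2$. So if $|S|\ge2ad$ for a positive integer $d$, then $D[S]$ has a vertex of in-degree at least $d$, and a vertex of out-degree at least $d$.

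A *switch* consists of four distinct vertices, two *entrances* and two *exits*, with all four arcs from the entrances to the exits.

**Lemma 4.** *Every set of $s=9a^2$ vertices contains a switch.*

*Proof.* By (T), the average in-degree within the set is at least $4a$. By convexity, $\sum_y\binom{d^-(y)}2\ge s\binom{4a}2\ge6a^2s>\binom s2$. So some two vertices have two common out-neighbours in the set. ∎

Call a set $W\subseteq V$ *$M$-thin* if, for every nonempty $S\subseteq W$, the digraph $D[S]$ has a vertex of out-degree at most $M$ and a vertex of in-degree at most $M$. Subsets of $M$-thin sets are $M$-thin. Adding $g$ vertices to an $M$-thin set gives an $(M+g)$-thin set.

**Lemma 5.** *Let $A,B\subseteq F$ be disjoint $m$-sets, let $t$ be a positive integer, and suppose $\kappa\ge|F|+2tm$. Then there are $m$ disjoint paths from $A$ to $B$ whose inner vertices avoid $F$ and form a $2m$-thin set of size at most $n/t$.*

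*Proof.* Call a system of $m$ disjoint paths from $A$ to $B$ with no inner vertex in $F$ a *linkage*. Choose $t$ out-neighbours of each vertex of $A$ and $t$ in-neighbours of each vertex of $B$, all distinct and outside $F$. By (M), these two sets are joined by $tm$ disjoint paths in $D-F$. The paths define a $t$-regular bipartite multigraph between $A$ and $B$, which decomposes into $t$ perfect matchings. So there are $t$ linkages with disjoint sets of inner vertices.

Take a linkage whose set $L$ of inner vertices is smallest. Then $|L|\le n/t$.

Suppose that a nonempty $S\subseteq L$ induces minimum out-degree greater than $2m$. For each path $Q$ of the linkage that meets $S$, let $s_Q$ be its first vertex in $S$. This vertex has an out-neighbour $y_Q\in S$ that is not among the first two vertices of $S$ on any path. Let $\pi(Q)$ be the path containing $y_Q$.

Take a cycle of the map $\pi$, possibly a fixed point. Replace each $Q$ on this cycle by its initial segment up to $s_Q$, followed by the final segment of $\pi(Q)$ from $y_Q$. Each path on the cycle supplies one initial segment and one later final segment, and its second vertex in $S$ is omitted. We obtain a smaller linkage, a contradiction. The argument for in-degrees is dual. ∎

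## 3. Closing paths into a single cycle

A *block* is a switch or a single vertex. A single vertex is both the entrance and the exit of its block. Entrances and exits are called *ports*, so a switch has four ports and a single vertex has two. A *wire* is a path with at least one arc that goes from an exit to an entrance. It *uses* these two ports.

Let $u,v$ be distinct vertices, each declared to be either an entrance or an exit. A *$u$–$v$ chain* consists of disjoint blocks $B_1,\dots,B_h$ avoiding $u$ and $v$, where $h\ge0$, and $h+1$ wires that are single arcs. There is one wire between each two consecutive members of $u,B_1,\dots,B_h,v$, and no port is used twice. **The wires may point either way along the sequence.**

An *oriented path* is a sequence of distinct vertices with a specified arc, in either direction, between each two consecutive ones. It is *antidirected* if each of its vertices is a source or a sink of it.

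**Lemma 6.** *Let $u,v\in F$ be distinct, each declared an entrance or an exit, and suppose $\kappa\ge|F|+36a^3$.*

*(i) There is a $u$–$v$ chain with at most $2a$ blocks, all avoiding $F$.*

*(ii) There is an antidirected $u$–$v$ path with at most $4a$ inner vertices, all outside $F$, in which each of $u,v$ is a source if declared an exit and a sink if declared an entrance.*

*Proof.* Put $N=36a^3$. Choose $N$ neighbours of $u$ outside $F$: out-neighbours if $u$ is an exit, and in-neighbours otherwise. Do the same for $v$. Join these two sets by $N$ disjoint paths in $D-F$.

Replace each path by a shortest path with the same ends in the underlying undirected graph on its vertex set. The new path is induced, so it has at most $2a$ vertices. Adding $u$ and $v$ gives internally disjoint oriented $u$–$v$ paths $R_1,\dots,R_N$ with the required directions at both ends.

Write $R_i=r_{i,0}r_{i,1}\cdots$, where $r_{i,0}=u$. Let $L_j$ be the set of inner vertices of the form $r_{i,j}$. The layers $L_1,\dots,L_{2a}$ are disjoint.

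(i) Call $i$ *alive at time $j$* if there is a $u$–$r_{i,j+1}$ chain with $j$ blocks, lying in $L_1,\dots,L_j$ respectively, whose last wire is the arc of $R_i$ between $r_{i,j}$ and $r_{i,j+1}$. Here $r_{i,j+1}$ counts as an entrance if it is the head of this arc, and as an exit otherwise.

All indices are alive at time $0$. If some $i$ alive at time $j$ has $r_{i,j+1}=v$, we are done. Otherwise consider the vertices $r_{i,j+1}$ with $i$ alive at time $j$. They are of three kinds.

- Suppose one arc of $R_i$ enters $r_{i,j+1}$ and the other leaves it. Append this vertex as a block, followed by the next arc of $R_i$. Then $i$ is alive at time $j+1$.
- Let $S$ be the set of those vertices that are sinks of their paths. Suppose $r_{i,j+1}$ is an entrance of a switch contained in $S$, whose other entrance is $r_{i',j+1}$. Take the chain for $i'$, whose last wire uses the entrance $r_{i',j+1}$. Append the switch and then the next arc of $R_i$, which uses the entrance $r_{i,j+1}$. So $i$ is alive at time $j+1$. The vertices of $S$ that are not entrances of switches in $S$ contain no switch, so there are fewer than $9a^2$ of them.
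- Sources are treated dually, using the two exits of a switch.

Fewer than $18a^2$ indices die at each step, so fewer than $N$ die in $2a$ steps. Each $R_i$ has at most $2a$ inner vertices, so we reach $v$ by time $2a$.

(ii) Now call $i$ alive at time $j$ if there is an antidirected $u$–$r_{i,j+1}$ path with the following properties. It has the required direction at $u$. Its inner vertices lie in $L_1\cup\dots\cup L_j$, at most two in each layer. Its last arc is the arc of $R_i$ between $r_{i,j}$ and $r_{i,j+1}$.

Proceed as in (i). If $r_{i,j+1}$ is a source or a sink of $R_i$, then $i$ stays alive. Let $S$ be the set of vertices $r_{i,j+1}$, with $i$ alive, at which $R_i$ has the form $r_{i,j}\to r_{i,j+1}\to r_{i,j+2}$. If $r_{i,j+1}\in S$ has an out-neighbour $r_{i',j+1}\in S$, extend the path for $i'$ as
$$\cdots\to r_{i',j+1}\leftarrow r_{i,j+1}\to r_{i,j+2}.$$
Thus $i$ stays alive. The vertices of $S$ with no out-neighbour in $S$ are independent, so there are at most $a$ of them. The remaining orientation is dual. At most $2a$ indices die at each step, and we again reach $v$. ∎

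**Lemma 7 (closing lemma).** *Let $k,t$ be positive integers, let $X,Y\subseteq F$ be disjoint $k$-sets, and suppose $\kappa\ge|F|+36a^3+60tak$. Then there is a $60ak$-thin set $W\subseteq V\setminus F$ with $|W|\le20ak+n/t$ and the following property. Any $k$ disjoint paths from $Y$ to $X$ in $D-W$ lie on a single cycle whose remaining vertices are exactly those of $W$.*

*Proof.* Declare the vertices $x_1,\dots,x_k$ of $X$ to be exits, and the vertices of $Y$ to be entrances. By Lemma 4, choose disjoint switches $S_1,\dots,S_k$ outside $F$.

Apply Lemma 6(i) repeatedly, always avoiding $F$ and all earlier blocks. Join $x_i$ to a port of $S_i$ by a chain for each $i\le k$. Join a port of $S_i$ to a port of $S_{i+1}$ by a chain for each $i<k$. Use a fresh port each time, which needs at most three ports of each $S_i$. All the blocks, including the $S_i$, have at most $4k+8a(2k-1)\le20ak$ vertices in total.

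There are equally many exits and entrances, and each wire uses one of each. So the set $A$ of unused exits and the set $B\supseteq Y$ of unused entrances have the same size $m$. Since $A$ lies in the blocks, $m\le20ak$. The sets $A$ and $B$ are disjoint, because both ports of every single-vertex block are used.

Join $A$ to $B$ by $m$ further wires using Lemma 5, with $F$ enlarged by the blocks. Now every port is used exactly once. Let $W$ consist of the vertices of the blocks and the inner vertices of the wires. It has the stated size and thinness.

Given $k$ disjoint paths from $Y$ to $X$ in $D-W$, contract each of these paths and each block to a node, and regard each wire as an arc. In the resulting directed multigraph, every node has equal in-degree and out-degree. Its underlying graph is connected, because each given path ends at some $x_i$ and the chains connect all the $x_i$ and all the blocks. Hence it has an Euler tour.

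Follow this tour in $D$. At a contracted path, traverse that path. At a switch, use the arc from the entrance where the tour arrives to the exit where it leaves. Every port is used exactly once, so we visit every vertex of $W$ and of the given paths exactly once. ∎

## 4. Domination that survives the deletion of a thin set

Put $q=10a$. A set $Z\subseteq V$ *guards* $S$ if every vertex of $S\setminus Z$ has at least $q$ out-neighbours in $Z$. We do not require $Z\subseteq S$. Let $\gamma(S)$ be the least size of a set guarding $S$. The function $\gamma$ is monotone, and
$$\gamma(S)\le|S|,\qquad\gamma(S\cup S')\le\gamma(S)+\gamma(S').$$

**Lemma 8.** *(i) Every nonempty set $S$ is guarded by a subset of $S$ of size at most $4a(q+\ln|S|)$.*

*(ii) If $S$ is $M$-thin, where $M\ge1$, then $\gamma(S)\le5aq+4a\ln(aqM)$.*

*Proof.* (i) Start with $Z=\emptyset$. At every stage give each $v\in S\setminus Z$ the weight $2^{-|N^+(v)\cap Z|}$. By (T), some $u\in S\setminus Z$ and its in-neighbours carry at least a $1/(2a)$ fraction of the total weight. Moving $u$ into $Z$ multiplies the total weight by at most $1-1/(4a)$.

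Do this $\lfloor4a(q+\ln|S|)\rfloor$ times, or until $Z=S$. The remaining weight is at most $e^{-q+1/4}<2^{-q}$, so $Z$ guards $S$.

(ii) Order $S$ so that each vertex has at most $M$ later out-neighbours. Scan $S$ in this order, starting with $Z_0=\emptyset$. Add a vertex to $Z_0$ if it has no in-neighbour, and fewer than $q$ out-neighbours, in the current $Z_0$.

Each vertex of $Z_0$ has fewer than $q$ earlier neighbours in $Z_0$. So the underlying graph on $Z_0$ is $q$-colourable, and $|Z_0|\le aq$. A vertex of $S$ not guarded by $Z_0$ is a later out-neighbour of a vertex of $Z_0$. There are at most $aqM$ such vertices, and we guard them using (i). ∎

**Lemma 9 (domination lemma).** *For every positive integer $\theta$ there is a set $Z$ with $|Z|\le8a^2q\theta$ and the following property. Let $G$ consist of $Z$ and all vertices with at least $q$ out-neighbours in $Z$. Then $\gamma(N^+(v)\cap G)\ge\theta$ for every $v\notin G$.*

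*Proof.* Put $h=4aq\theta$ and $R_1=V$. Given $R_i$, if $\gamma(R_i)\le h$, put $A_i=R_i$ and stop. Otherwise choose $A_i\subseteq R_i$ with $\gamma(A_i)=h$. This is possible because adding a vertex increases $\gamma$ by at most one. Then put
$$R_{i+1}=\{v\in R_i\setminus A_i:\ \gamma(N^+(v)\cap A_i)\le\theta-1\}.$$

Suppose the process stops at a step $i\le2a$. Let $Z$ be the union of smallest guarding sets for $A_1,\dots,A_i$. Then $|Z|\le2ah$, and every $A_j$ lies in $G$. Any $v\notin G$ belongs to $R_j\setminus(A_j\cup R_{j+1})$ for some $j<i$. Thus $\gamma(N^+(v)\cap A_j)\ge\theta$, as required.

Otherwise we have disjoint sets $A_1,\dots,A_{2a}$, each with $\gamma(A_i)=h$. We choose sets $T_i\subseteq A_i$ of size $2q$, in decreasing order of $i$.

At step $i$, let $T=\bigcup_{j>i}T_j$, so that $T\subseteq R_{i+1}$. Let $E$ be the set of vertices of $A_i$ that have an in-neighbour in $T$ or at least $q$ out-neighbours in $T$. The vertices of the second kind are guarded by $T$. Hence
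$$\gamma(E)\le|T|(\theta-1)+|T|\le(2a-1)\cdot2q\theta\le h-2q.$$
It follows that $|A_i\setminus E|\ge\gamma(A_i\setminus E)\ge2q$. Choose $T_i\subseteq A_i\setminus E$.

Every arc between two different sets $T_i$ goes from the lower index to the higher, and each vertex is the tail of fewer than $q$ such arcs. So there are fewer than $4aq^2$ of them. Choose one vertex from each $T_i$, uniformly and independently. The expected number of arcs spanned is less than $4aq^2/(2q)^2=a$.

Thus some $2a$ vertices span at most $a-1$ arcs. Deleting one end of each arc leaves an independent set of size at least $a+1$, a contradiction. ∎

## 5. Hamilton cycles

**Proposition 10.** *Let $t$ be a positive integer, suppose $\kappa\ge10^6ta^5$, and let $e$ be an arc. Then $e$ lies on a cycle of length $\ell$ for every integer $\ell$ with*
$$\min\{n,\ 10^6a^5+n/t\}\le\ell\le n.$$

Theorem 1 follows by taking $t=1$ and $\ell=n$. For a Hamilton path from $u$ to $v$, take $e=vu$, adding this arc if it is absent. Adding an arc neither increases $\alpha$ nor decreases $\kappa$.

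*Proof.* **Step 1: dominating sets.** Let $D_0$ be $D$ with the two ends of $e$ deleted. In this proof, $\gamma$ is computed in $D_0$.

Apply Lemma 9 and its dual to $D_0$ with $\theta=125a^2$. Each gives a set of size at most $10^4a^5$. Let $Z\subseteq V(D_0)$ be a set of exactly $2\cdot10^4a^5$ vertices containing both. Call a vertex outside $Z$ *out-good* if it has at least $q$ out-neighbours in $Z$, and *in-good* if it has at least $q$ in-neighbours in $Z$.

We have $\ln|Z|\le10a$. So Lemma 8(i) and its dual, applied to $Z$, give two subsets of $Z$ of size at most $80a^2$ each. Let $P\subseteq Z$ be a set of exactly $160a^2$ vertices containing both. Then
$$\text{every vertex of }Z\setminus P\text{ has at least }10a\text{ in-neighbours and }10a\text{ out-neighbours in }P.\tag{1}$$

**Step 2: the absorbing structure.** For each $z\in P$ and $1\le j\le6a$, choose an out-neighbour $z_j^+$ and an in-neighbour $z_j^-$ of $z$. Choose all these vertices distinct and in $V(D_0)\setminus Z$.

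By applying Lemma 6(ii) repeatedly and concatenating, we find disjoint antidirected paths $I_j$ and $O_j$ in $D_0-Z$, for $1\le j\le6a$, such that:

- $I_j$ contains every $z_j^+$ with $z\in P$ as a sink, and both ends of $I_j$ are sinks;
- $O_j$ contains every $z_j^-$ with $z\in P$ as a source, and both ends of $O_j$ are sources;
- each path has at most $5a|P|=800a^3$ vertices.

Fewer than $3\cdot10^4a^5$ vertices have to be avoided in each application.

Let $X$ consist of the sinks of these paths and the head of $e$. Let $Y$ consist of their sources and the tail of $e$. Each $I_j$ has one extra sink and each $O_j$ has one extra source, so $|X|=|Y|=:k\le5000a^4$.

Put $F=Z\cup X\cup Y$, so that $|F|\le3\cdot10^4a^5$. Lemma 7 gives a set $W$ that is $3\cdot10^5a^5$-thin and has size at most $10^5a^5+n/t$. Put $U=V\setminus(F\cup W)$. We claim that
$$\text{every }v\in U\text{ that is not out-good has at least }10a\text{ out-good out-neighbours in }U.\tag{2}$$

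Let $G$ be the set from our application of Lemma 9. Every vertex of $G\cap U$ is out-good. So $v\notin G$, and $\gamma(N^+(v)\cap G)\ge125a^2$. If (2) fails for $v$, then $N^+(v)\cap G$ lies in the union of $W$, $F$ and at most $10a$ further vertices. It is therefore $10^6a^5$-thin, and Lemma 8(ii) gives
$$\gamma(N^+(v)\cap G)\le50a^2+4a\ln(10^7a^7)\le118a^2,$$
a contradiction. This proves (2). Its dual holds in the same way.

**Step 3: covering by paths with good ends.** By the bounds on $\ell$, we can choose $U'\subseteq U$ with $|U'|=\ell-|F\cup W|$. We find at most $4a$ disjoint paths in $U$ that cover $U'$ and at most $4a$ other vertices. Each will start at an in-good vertex and end at an out-good vertex.

Let $U_1$, $U_2$, $U_3$ be the sets of vertices of $U'$ that are, respectively, in-good only, neither in-good nor out-good, and out-good only. Partition each of these sets into at most $a$ paths, which we call the *old* paths.

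For each last vertex $v$ of an old path in $U_1\cup U_2$, choose an out-good out-neighbour $f(v)\in U$. For each first vertex $v$ of an old path in $U_2\cup U_3$, choose an in-good in-neighbour $g(v)\in U$. There are at most $4a$ choices to make. By (2) and its dual, the chosen vertices can be taken distinct from each other and from the at most $6a$ ends of old paths.

Add all the arcs $v\to f(v)$ and $g(v)\to v$. If $f(v)$ lies on an old path, necessarily in $U_3$, delete the old arc entering it. If $g(v)$ lies on an old path, necessarily in $U_1$, delete the old arc leaving it.

In the resulting digraph all in-degrees and out-degrees are at most one. Its vertices fall into three disjoint groups:
$$U_1\cup\operatorname{im}g,\qquad U_2,\qquad U_3\cup\operatorname{im}f.$$
Old arcs stay within a group, and new arcs go to a later group. So there is no cycle, and we have a family of disjoint paths. Each added arc comes with either one new vertex or one deleted arc, so there are still at most $3a$ paths.

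Every vertex of the first two groups has an outgoing arc, and every vertex of the last two groups has an incoming arc. So all paths start in the first group, whose vertices are in-good, and end in the third, whose vertices are out-good.

The vertices of $U'$ not yet covered are both in-good and out-good. Partition them into at most $a$ further paths. This gives the required family. Let $d\le4a$ be the number of covered vertices outside $U'$.

**Step 4: moving the ends into $P$.** Extend each of these paths at both ends by a vertex of $Z$, using distinct vertices. This is possible because $q\ge8a$. Partition the unused vertices of $Z\setminus P$ into at most $a$ further paths.

We now have $p\le5a$ disjoint paths with ends in $Z$ and no inner vertex in $P$. By (1), we can extend them so that all their ends lie in $P$, using at most $10a$ vertices of $P$ in total.

Discard $d$ unused vertices of $P$. At least $160a^2-14a\ge6a$ unused vertices of $P$ remain. By (GM), partition them into exactly $6a-p$ paths.

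Altogether we have disjoint paths $Q_1,\dots,Q_{6a}$ in $U\cup Z$ with all ends in $P$. They cover exactly $|U'|+|Z|$ vertices.

**Step 5: closing the cycle.** If $Q_j$ runs from $y$ to $z$, prepend $y_j^-$ and append $z_j^+$. This gives a path from $Y$ to $X$.

Deleting the sink $z_j^+$ from $I_j$ leaves two antidirected paths of even order, possibly empty. Their vertices can be partitioned into arcs, each going from $Y$ to $X$. The same holds for $O_j-y_j^-$.

These arcs, the extended paths $Q_j$ and the arc $e$ form $k$ disjoint paths from $Y$ to $X$ in $D-W$. By the choice of $W$, they lie on a cycle of length
$$|W|+|X\cup Y|+|Z|+|U'|=\ell.\qquad∎$$

## 6. All cycle lengths

We prove Theorem 2. Assume $\kappa\ge10^8a^9$. We treat three ranges of lengths.

### Long cycles: $n/(8a^4)\le\ell\le n$

Apply Proposition 10 with $t=16a^4$. Since $n>10^8a^9$, we have $10^6a^5+n/t\le n/(8a^4)$.

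### Intermediate cycles: $3a+1\le\ell\le n/(8a^4)$

Put $r=\lfloor(\ell-1)/a\rfloor-2\ge1$. Then $a(r+2)\le\ell-1$ and $\ell\le a(r+3)\le4ar$.

Let $B(v)$ be the set of vertices reachable from $v$ in at most $r$ steps. If $B(v)\ne V$, then each of the distance layers $1,\dots,r$ from $v$ is a vertex cut. Hence
$$|B(v)|\ge\min\{n,r\kappa\}\ge8a^4\ell.$$

By a theorem of Chvátal and Lovász [6], every digraph has an independent set $J$ that can be reached from every vertex in at most two steps. Here $|J|\le a$. So for each $v\in J$ there are a vertex $\varphi(v)\in J$ and a set $S_v\subseteq B(v)$ of size at least $8a^3\ell$ such that every vertex of $S_v$ reaches $\varphi(v)$ in at most two steps. In particular, $\operatorname{dist}(v,\varphi(v))\le r+2$.

Choose $v$ on a cycle of the map $\varphi$. Then $\operatorname{dist}(\varphi(v),v)\le(a-1)(r+2)$. So for all $x,y\in S_v$,
$$\operatorname{dist}(y,x)\le2+(a-1)(r+2)+r\le\ell-1.$$

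By (T), some $y\in S_v$ has at least $4a^2\ell$ in-neighbours in $S_v$. By (T) again, one of them, $x$, satisfies $|N^+(x)\cap N^-(y)|\ge2a\ell$. The arc $xy$ lies on a cycle $C$ of length at most $\ell$. At least $a\ell$ vertices of $N^+(x)\cap N^-(y)$ lie outside $C$, and by (GM) they contain a path with $\ell$ vertices. Inserting its first $\ell-|C|$ vertices between $x$ and $y$ gives an $\ell$-cycle.

### Short cycles: $2a+1\le\ell\le3a$

Suppose there is no $\ell$-cycle. Call a cycle *induced* if its vertex set spans no other arc. Every digraph with a cycle has an induced one, namely a shortest one. Induced cycles of $D$ have length at most $2a+1\le\ell$. Let $\Gamma$ be the undirected graph on $V$ formed by the arcs that lie on induced cycles. Then every set that is independent in $\Gamma$ induces an acyclic subdigraph of $D$.

We claim that all degrees in $\Gamma$ are less than $\Delta:=6a^2$. Otherwise, by duality, we may assume that some vertex $y$ is the head of at least $3a^2\ge a\ell$ arcs lying on induced cycles. By (GM), their tails contain a path $x_0x_1\cdots x_{\ell-1}$. An induced cycle $C$ through $x_0y$ contains no in-neighbour of $y$ other than $x_0$. Inserting $x_1,\dots,x_{\ell-|C|}$ between $x_0$ and $y$ gives an $\ell$-cycle. This contradiction proves the claim.

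Colouring $\Gamma$ greedily, we can partition any $S\subseteq V$ into at most $\Delta$ acyclic sets. An acyclic digraph has a *kernel*, that is, an independent set in which every other vertex has an out-neighbour. So $S$ has a subset $K(S)$ of size at most $b:=a\Delta$ in which every vertex of $S\setminus K(S)$ has an out-neighbour.

Put $m=5ab+1=30a^4+1$, and note that $\kappa>2mb\Delta$. Let $V_1=V$. For $j=1,\dots,m$, let $Z_j=K(V_j)$, and obtain $V_{j+1}$ from $V_j$ by deleting $Z_j$ and its neighbours in $\Gamma$. At most $mb\Delta$ vertices are deleted in total, so all the $Z_j$ are nonempty.

Since all out-degrees exceed $2mb\Delta$, we can greedily choose an out-neighbour $z'\in V_{m+1}$ of each $z\in\bigcup_jZ_j$, so that the vertices $z'$ are distinct and pairwise nonadjacent in $\Gamma$. Each $z'$ has an out-neighbour in every $Z_j$.

Choose $z_j\in Z_j$ for $1\le j\le m$, uniformly and independently. Given $z_i$, the probability that $z_i'$ has no out-neighbour among the other $z_j$ is at most
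$$(1-1/b)^{m-1}<e^{-5a}<1/m.$$
So for some choice, the set $\{z_1,z_1',\dots,z_m,z_m'\}$ induces minimum out-degree at least one, and therefore contains a cycle. But this set is independent in $\Gamma$, a contradiction. This completes the proof of Theorem 2. ∎

## 7. Linkages

We prove Theorem 3. Let $u_1,\dots,u_k,v_1,\dots,v_k$ be the given terminals.

**A small set that realises every pairing.** We use dependent random choice. Put $d=49ak^3$ and $s=8ad=392a^2k^3$. Let $S$ be any set of $s$ non-terminal vertices. Obtain $H$ from $D[S]$ by deleting one arc of each 2-cycle, so that $\alpha(H)\le a$.

By (T), fewer than $2ad$ vertices have in-degree less than $d$ in $H$, and the same holds for out-degree. So at least $s/2$ vertices have both degrees at least $d$. Choose such a vertex $w$ uniformly at random. Then choose $k$-sets $X\subseteq N_H^-(w)$ and $Y\subseteq N_H^+(w)$ uniformly and independently. These sets are disjoint.

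Call an ordered pair $(x,y)$ *poor* if $|N_H^+(x)\cap N_H^-(y)|<3k$. The expected number of poor pairs in $X\times Y$ is at most
$$s^2\cdot\frac{3k}{s/2}\cdot\frac{k^2}{d^2}=\frac{48ak^3}{d}<1.$$
Fix $X=\{x_1,\dots,x_k\}$ and $Y=\{y_1,\dots,y_k\}$ with no poor pair. Each pair in $X\times Y$ is joined by at least $k$ paths of length two with middle vertex in $S\setminus(X\cup Y)$. So every bijection from $X$ to $Y$ is realised by disjoint paths in $D[S]$.

**Connecting the terminals.** Declare the $u_i$ and $y_i$ to be exits, and the $v_i$ and $x_i$ to be entrances. By Lemma 6(i), find a $u_i$–$x_i$ chain and a $y_i$–$v_i$ chain for every $i$, with all blocks disjoint from each other, from $S$ and from the terminals. The blocks have at most $16ak$ vertices in total.

As in Lemma 7, join the unused exits to the unused entrances by further wires, using Lemma 5 with $t=1$. The inner vertices of these wires avoid $S$, the terminals and the blocks. All these steps are possible because
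$$\kappa\ge s+2k+48ak+36a^3.$$

Contract each block to a node. Contract all the terminals to one node $\sigma$, and contract $X\cup Y$ to one node $\rho$. Regard each wire as an arc. Every node has equal in-degree and out-degree, so every cut has equally many arcs in its two directions.

The chains give $2k$ edge-disjoint $\sigma$–$\rho$ paths in the underlying multigraph. So every cut separating $\sigma$ from $\rho$ has at least $k$ arcs in each direction. By the arc version of Menger's theorem, there are $k$ arc-disjoint paths from $\sigma$ to $\rho$. After their arcs are deleted, every set of nodes containing $\rho$ but not $\sigma$ has $k$ more arcs leaving it than entering it. So there are $k$ further arc-disjoint paths from $\rho$ to $\sigma$.

Each port is used by only one wire, so these $2k$ paths lift to disjoint paths in $D$. Of these, $k$ go from $\{u_1,\dots,u_k\}$ to $X$, and $k$ go from $Y$ to $\{v_1,\dots,v_k\}$. None has an inner vertex in $S$. Finally, use disjoint paths in $D[S]$ to join the path that starts at $u_i$ to the path that ends at $v_i$, for every $i$. ∎

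## 8. Concluding remark

Let $f_0(a)$ be the least connectivity that forces a Hamilton cycle in digraphs with $\alpha\le a$. Replacing each edge of $K_{a-1,a}$ by a 2-cycle shows that $f_0(a)\ge a$. Hence
$$a\le f_0(a)\le10^6a^5.$$
We have not optimised the exponent. Under the stronger hypothesis $\alpha_2\le a$, the bound of Li and Ning [16] remains better than ours. Whether $f_0$ is linear remains open.
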